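\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Yau's nodal lower bound for the Dirichlet fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We show that the lower bound in Yau's nodal set conjecture fails for the restricted Dirichlet fractional Laplacian, for all $s\in(0,1)$ and in all dimensions $n\ge2$. In the plane we find the optimal exponent. In any smooth bounded domain, an eigenfunction with a large eigenvalue $k^{2s}$ has nodal length at least $ck^{1/3}$. A generic smooth strictly convex domain has a sequence of eigenfunctions with nodal length $k^{1/3+o(1)}$, which are positive outside a boundary layer of width $k^{-2/3+o(1)}$.

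\medskip
\noindent{\bf AMS classification codes:} Primary: 35R11, Secondary: 35P20, 35B05.

\section{Introduction}

In this paper we study how small the zero set of a high-frequency eigenfunction of a non-local operator can be.

A real solution of $-\Delta u=k^2u$ vanishes somewhere in each ball of radius $C/k$. Yau \cite{Yau} conjectured that the nodal set of a Laplace eigenfunction has $(n-1)$-dimensional measure of order $k$. The lower bound was proved by Br\"uning \cite{Br} and Yau for $n=2$, by Donnelly and Fefferman \cite{DF} for analytic metrics, and by Logunov \cite{Lo} for smooth ones. In a Euclidean domain it holds regardless of the shape of the boundary.

We consider the same question for the {\bf restricted} Dirichlet fractional Laplacian. This operator models a confined relativistic particle and generates the killed stable process. Let $s\in(0,1)$, $n\ge2$, and let $A=(-\Delta)^s$ be the Fourier multiplier $|\xi|^{2s}$ in $\R^n$. For a smooth bounded domain $\Omega$ we put
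$$
\Ht^m(\Omega)=\{u\in H^m(\R^n)\colon \operatorname{supp}u\subset\overline\Omega\}.
$$
Its dual is the space $H^{-m}(\Omega)$ of restrictions to $\Omega$. We write the spectral parameter as $\lambda=k^{2s}$ and set $P=A-\lambda$. An {\bf eigenfunction} is a real non-zero $u\in\Ht^s(\Omega)$ such that $Pu=0$ in $\Omega$. Its nodal set is $Z(u)=\{x\in\Omega\colon u(x)=0\}$. The wavelength is still of order $1/k$, so Yau's lower bound takes the form
\begin{equation}\label{yau}
\mathcal H^{n-1}(Z(u))\ge c(\Omega,s)\,k\qquad\text{for large }k.
\end{equation}

Little is known about nodal sets of this operator in general domains. Frank \cite{Fr} asked for an analogue of Courant's theorem, and Accornero and Enciso \cite{AE} recently showed that the second eigenfunction can have arbitrarily many nodal domains. For the Steklov problem and the Dirichlet-to-Neumann map, the questions of density and size of nodal sets were posed in \cite{GP}. Density of interior Steklov nodal sets was disproved in \cite{BG}. The work closest to ours is \cite{EG}, where deformed disks are constructed with a clamped plate eigenfunction of arbitrarily high frequency and no zeros in a fixed smaller disk. That operator is local, and the domain there depends on the eigenfunction. To our knowledge, neither \eqref{yau}, nor a weaker power bound, nor the density of $Z(u)$ at high frequency has been proved or disproved for the restricted fractional Laplacian.

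\medskip
The paper is organized as follows. Section \ref{s:pre} recalls the Caffarelli--Silvestre extension and a factorization of the Helmholtz operator. In Section \ref{s:low} we prove that $\mathcal H^1(Z(u))\ge ck^{1/3}$ in every smooth bounded planar domain (Theorem \ref{T:low}).

Sections \ref{s:bd} and \ref{s:wg} deal with the boundary behavior of solutions and with whispering gallery quasimodes. In Section \ref{s:pert} we turn quasimodes into eigenfunctions by perturbing the boundary. There we also meet an effect with no local counterpart: the equation $Pv=0$ has solutions which are {\bf positive} in $\Omega$, however large $k$ is. They blow up at the boundary like $\operatorname{dist}^{s-2}$, as does the second shape variation of an eigenfunction.

In Section \ref{s:main} we use this to disprove \eqref{yau} and the density of nodal sets (Theorem \ref{T:main}). Both fail for a Baire generic smooth strictly convex planar domain and, if $n\ge3$, for a generic solid torus of revolution with such a cross-section. For $n=2$ the exponent $1/3$ turns out to be optimal.

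\medskip
The letters $C$ and $c$ stand for positive constants independent of $k$, which is always assumed large. We write $\|\cdot\|_m$ for the norm in $H^m(\R^n)$, $\|\cdot\|=\|\cdot\|_0$, and $d$ for the signed distance to $\partial\Omega$, positive in $\Omega$. We fix $d_0>0$ such that $d$ is smooth for $|d|<5d_0$. We also fix a cutoff function $\chi=\chi(d)$, equal to $1$ for $|d|\le d_0$ and supported in $|d|<2d_0$.

\section{Extension and factorization}\label{s:pre}

We use the extension of \cite{CS} in the following form. Let
$$
\mathsf H=L_2(\R_+,c_sy^{1-2s}dy),\qquad \mathsf V=\{V\in\mathsf H\colon V'\in\mathsf H\},\qquad
\psi(y)=\tfrac{2^{1-s}}{\Gamma(s)}\,y^sK_s(y),
$$
where $c_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. Then $\psi(0)=1$, and $\psi_\tau(y)=\psi(\tau y)$ satisfies
\begin{equation}\label{cs0}
(V',\psi_\tau')_{\mathsf H}+\tau^2(V,\psi_\tau)_{\mathsf H}=\tau^{2s}V(0),\qquad V\in\mathsf V,\ \tau>0.
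\end{equation}
In particular, the form $\mathfrak t(V,Y)=(V,Y)_{\mathsf V}-V(0)\overline{Y(0)}$ satisfies $\mathfrak t(V,V)=\|V-V(0)\psi\|_{\mathsf V}^2$.

For $z\in\Ht^s(\Omega)$ define the extension $Ez$ by $\widehat{Ez}(\xi,y)=\widehat z(\xi)\psi(|\xi|y/k)$. If $W\in H^1(\R^n;\mathsf H)\cap L_2(\R^n;\mathsf V)$ and $w=W|_{y=0}$, then \eqref{cs0} gives
\begin{equation}\label{cs}
\int\limits_{\R^n}\Big(k^{-2}(\nabla_xW,\nabla_xEz)_{\mathsf H}-(W,Ez)_{\mathsf H}+\mathfrak t(W,Ez)\Big)dx=\lambda^{-1}\pr{Pw}{z}.
\end{equation}
Since $\Omega$ is bounded and $n>2-2s$, the computation in \cite[Lemma 1]{BN} yields
\begin{equation}\label{csL2}
\|Ez\|^2_{L_2(\R^n;\mathsf H)}=Ck^{2-2s}\int|\xi|^{2s-2}|\widehat z|^2d\xi\le Ck^{2-2s}\|z\|_{s-1}^2.
\end{equation}

Next, following \cite{Kw}, we consider the function $\mathsf M(z)=(z-1)/(z^s-1)$. The Cauchy formula in $\mathbb C\setminus(-\infty,0]$ gives
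\begin{equation}\label{stj}
\mathsf M(z)=1+\int\limits_0^\infty\frac{z}{z+t}\,\frac{m(t)}{t}\,dt,\qquad
m(t)=\frac{\sin\pi s}{\pi}\,\frac{(1+t)t^s}{|t^se^{i\pi s}-1|^2}>0.
\end{equation}
The operator $M=\mathsf M(-\Delta/k^2)$ is elliptic of order $2-2s$, and
\begin{equation}\label{fact}
PM=MP=k^{2s-2}(-\Delta-k^2).
\end{equation}
Let $G_t>0$ be the kernel of $(t-\Delta)^{-1}$, and put $J=\int_0^\infty G_t\,m(t)\,dt$, $J_k(x)=k^nJ(kx)$. By \eqref{stj},
\begin{equation}\label{jump}
Mw(x)=w(x)+\mathrm{p.v.}\!\int\big(w(x)-w(\tilde x)\big)J_k(x-\tilde x)\,d\tilde x.
\end{equation}
By scaling, $J(x)\asymp|x|^{-n-2+2s}$ for $|x|\le1$ and $J(x)\asymp|x|^{-n-2s}$ for $|x|\ge1$.

\begin{lemma}\label{L:int}
{\rm(a)} There is a real $\Psi\in\bigcap_mH^m(\R^n)$ with the following property. If $w\in\bigcup_mH^m(\R^n)$ and $Pw=0$ in the ball $B(x,1/k)$, then $w(x)=\pr{w}{\Psi_x}$, where $\Psi_x=k^n\Psi(k(\cdot-x))$.

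{\rm(b)} Let $u$ be an eigenfunction with $Pu\in L_1(\R^n)$, and let $x\in\Omega$, $d=d(x)$. Then $u$ extends holomorphically to the complex ball of radius $d/10$ about $x$, and $|u|\le k^Cd^{-n}e^{kd}\|Pu\|_{L_1}$ there.
\end{lemma}

\begin{proof}
(a) Take a smooth radial symbol equal to $(|\xi|^{2s}-1)^{-1}$ for large $|\xi|$. Its kernel agrees with a Schwartz function away from the origin. Cutting the kernel off, we obtain $G$ supported in $B(0,1/2)$ with $(A-1)G=\delta-\Psi$, where $\Psi\in\bigcap_m H^m$. It remains to rescale and convolve with $w$.

(b) Since $\mathsf M(1)=1/s$, formula \eqref{stj} implies
$$
\frac1{z^s-1}=\frac1{s(z-1)}+\int\limits_0^\infty\frac{m(t)\,dt}{(1+t)(z+t)}.
$$
Let $G_{-1}$ be the outgoing Helmholtz kernel. Then $A-1$ has the radial fundamental solution $\mathcal G=s^{-1}\re G_{-1}+\int_0^\infty G_t\frac{m(t)}{1+t}dt$, and $u=k^{n-2s}\mathcal G(k\,\cdot)*Pu$. By the standard bounds for Bessel functions, $\mathcal G$ is holomorphic in the radius $\varrho$ for $|\arg\varrho|<\pi/4$, with $|\mathcal G|\le C(1+|\varrho|^{-n})e^{|\im\varrho|}$. If $\tilde x\notin\Omega$, a complex shift of $x$ by at most $d/10$ changes $\sqrt{(x-\tilde x)^2}$ by at most $d/4$. Since $Pu=0$ in $\Omega$, the claim follows.
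\end{proof}

\section{Lower bound in a planar domain}\label{s:low}

We begin with an auxiliary estimate.

\begin{lemma}\label{L:shift}
Let $u$ be an eigenfunction with $\|u\|=1$. Then $|\pr{Pu}{u(\cdot+h)}|\le C\lambda|h|$ for all $h\in\R^n$.
\end{lemma}

\begin{proof}
The left-hand side is at most $2\lambda$, so we may assume that $|h|$ is small. Let $\Phi\colon\R^n\to\R^n$ satisfy $\operatorname{Lip}(\Phi-\mathrm{id})\le C|h|$. If $\Phi(\Omega)\supset\Omega$, then $u\circ\Phi\in\Ht^s(\Omega)$ and $\pr{Pu}{u\circ\Phi}=0$. If $\Phi(\Omega)\subset\Omega$, then $\pr{P(u\circ\Phi^{-1})}{u}=0$. A change of variables by $\Phi$ multiplies the kernel in the Gagliardo form of $A$, and the density in the $L_2$ product, by $1+O(|h|)$. Thus in both cases
\begin{equation}\label{oneside}
|\pr{Pu}{u\circ\Phi}|\le C\lambda|h|.
\end{equation}

Put $a(x)=\chi(d(x))\big(d(x+h)-d(x)\big)$, so that $|a|+\operatorname{Lip}a\le C|h|$. Let $a_1=\max(a,0)$, $a_2=\min(a,0)$, $a_3=a$, and
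$$
\Phi_j(x)=x+h-a_j(x)\nabla d(x+h).
$$
Near $\partial\Omega$ we have $d\circ\Phi_j-d=a-a_j$, and this function has constant sign. So \eqref{oneside} applies to each $\Phi_j$. At every point one of $a_1,a_2$ equals $0$ and the other equals $a_3$. Hence $u(\cdot+h)=u\circ\Phi_1+u\circ\Phi_2-u\circ\Phi_3$, and the lemma follows.
\end{proof}

\begin{theorem}\label{T:low}
Let $\Omega\subset\R^2$ be a smooth bounded domain. There are $c,k_0>0$, depending on $\Omega$ and $s$, such that every eigenfunction with $k\ge k_0$ satisfies $\mathcal H^1(Z(u))\ge ck^{1/3}$.
\end{theorem}

\begin{proof}
Let $\|u\|=1$ and $\rho=|\xi|/k$. We first compare $u$ with a solution of the Helmholtz equation. We have $\int(\rho^{2s}-1)|\widehat u|^2d\xi=0$. By the L\'evy--Khintchine formula,
$$
(1+\rho^2)^{\frac{1-s}2}-1=\int\big(1-\cos(h\cdot\xi/k)\big)\,d\mu(h).
$$
The density of $\mu\ge0$ is $O(|h|^{s-3})$ and decays exponentially, so $\int|h|\,d\mu<\infty$. Lemma \ref{L:shift} therefore gives
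$$
\int(\rho^{2s}-1)\Big((1+\rho^2)^{\frac{1-s}2}-2^{\frac{1-s}2}\Big)|\widehat u|^2d\xi\le\frac Ck.
$$
The weight here is at least $c\min(|\rho-1|,1)^2(1+\rho)^{1+s}$.

Put $w=s^{-1}M^{-1}u\in H^{2-s}(\R^2)$ and $g=u-w$. By \eqref{fact}, $\Delta w+k^2w=0$ in $\Omega$. Since $|1-1/(s\mathsf M(\rho^2))|\le C\min(|\rho-1|,1)$, we get $\int(1+\rho)^{1+s}|\widehat g|^2d\xi\le C/k$. In particular, $u\in\Ht^{(1+s)/2}(\Omega)$ has zero trace on $\partial\Omega$. The trace theorem at scale $1/k$ now yields
\begin{equation}\label{wg}
\|g\|^2\le C/k,\qquad \|w\|_{L_2(\partial\Omega)}=\|g\|_{L_2(\partial\Omega)}\le C.
\end{equation}

Let $\Pi_j$ be the spectral projector of the conventional Dirichlet Laplacian in $\Omega$ for the interval $[j^2,(j+1)^2)$. By \cite[Theorem 1.3]{BH} and \cite{SS}, respectively, every $\varphi\in\Ran\Pi_j$ satisfies
$$
\|\partial_{\n}\varphi\|_{L_2(\partial\Omega)}\le C(j+1)\|\varphi\|,\qquad \|\varphi\|_{L_8}\le C(j+1)^{1/4}\|\varphi\|.
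$$
For $|j-k|\ge2$ we insert $\varphi=(-\Delta-k^2)^{-1}\Pi_jw$ into the identity
$$
\int_\Omega w\,(\Delta+k^2)\varphi=\int_{\partial\Omega}w\,\partial_{\n}\varphi.
$$
By \eqref{wg} this gives $\|\Pi_jw\|\le C/|j-k|$. So, up to an error of norm at most $1/10$, the function $w|_\Omega$ is a sum of boundedly many terms $\Pi_jw$ with $j=k+O(1)$. By the H\"older inequality,
\begin{equation}\label{noncon}
\|w\|_{L_2(S)}\le\tfrac1{10}+Ck^{1/4}|S|^{3/8}\qquad\text{for all measurable }S\subset\Omega.
\end{equation}

The last step follows the scheme of \cite{CM}; see also \cite{Ar}. Tile the plane by squares $Q$ of side $10/k$, and fix a small $\tau>0$. Call $Q$ good if $2Q\subset\Omega$ and
$$
0<\int_{2Q}w^2\le100\int_Qw^2,\qquad \int_Qg^2\le\tau\int_Qw^2.
$$
We have $\int_\Omega w^2=1+o(1)$. By \eqref{noncon}, the squares with $2Q\not\subset\Omega$ contribute at most $0.01+o(1)$ to this integral. Among the other squares, those violating the first condition contribute at most $0.04+o(1)$, and those violating the second contribute $o(1)$. Applying \eqref{noncon} to the union of the good squares, we see that its area is at least $ck^{-2/3}$. Hence there are at least $ck^{4/3}$ good squares.

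Rescale a good square to side $10$ and normalize $w$ in $L_2(Q)$. The normalized solutions of $\Delta w+w=0$ in $2Q$ satisfying the first condition form a compact subset of $C(\overline Q)$. Each of them changes sign in $Q$, because the first Dirichlet eigenvalue of $Q$ is less than $1$. Thus $w\ge c$ and $w\le-c$ on two subsets of $Q$ of area at least $c$.

For small $\tau$ it follows that $\{u>0\}$ and $\{u<0\}$ both occupy a fixed fraction of $Q$. By the relative isoperimetric inequality, each original good square contains nodal length at least $c/k$. Summation completes the proof.
\end{proof}

\section{Behavior near the boundary}\label{s:bd}

Let $h\in C^\infty(\mathbb S^1)$ satisfy $h+h''>0$. Then $h$ is the support function of a smooth strictly convex planar domain $\omega_h$. For $n=2$ we put $\Omega_h=\omega_h$. For $n\ge3$ we require in addition that $\overline{\omega}_h\subset\R_+\times\R$, and put
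$$
\Omega_h=\{(x',x_n)\colon(|x'|,x_n)\in\omega_h\}.
$$
In the latter case all functions are assumed invariant under $O(n-1)$, multiplicities are counted in this class, and $\Psi_x$ is replaced by its average over $O(n-1)$.

The admissible $h$ form an open subset $\mathfrak C$ of $C^\infty(\mathbb S^1)$, hence a Baire space. Near $\partial\omega_h$ we use the coordinates $(\theta,d)$ given by
$$
x=(h(\theta)-d)\,\n(\theta)+h'(\theta)\,\n'(\theta),\qquad \n=(\cos\theta,\sin\theta),
$$
and the vector field $T=\chi(d/2)\partial_\theta$.

From now on, $k$ runs through a sequence tending to infinity. All objects may depend on $k$, including $\Omega=\Omega_h$, but we assume that $h$ converges in $\mathfrak C$. We use the following terms.
\begin{itemize}
\item A quantity is {\bf moderate} if it is $O(k^C)$ for some $C$, and {\bf negligible} if it is $O(k^{-N})$ for all $N$.
\item A smooth function is moderate if its $C^l$ norm is at most $C_lk^{C(l+1)}$ for every $l$. It is negligible if all its $C^l$ norms are negligible.
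\item We write $u\in X^m$ if $\|T^lu\|_m\le C_lk^{C(l+1)}$ for every $l$. We write $u\in\Xt^m$ if also $\operatorname{supp}u\subset\overline\Omega$.
\end{itemize}
Bounds for families with further parameters are understood to be uniform.

Up to smoothing Fourier multipliers, $A$ and $M$ are pseudodifferential operators with symbol estimates uniform in $k$. Hence $P$, $M$ and their commutators with moderate differential operators act in the scale $X^m$ according to their orders.

\begin{lemma}\label{L:tan}
Let $(B,O,a)$ be either $(P,\Omega,s)$ or $(M,\R^n\setminus\overline\Omega,1-s)$. Suppose that $u\in\Ht^a(O)$ has moderate norm and $Bu=F$ in $O$, where $F\in X^{-a}$. Then $u\in X^a$.
\end{lemma}

\begin{proof}
The Fourier transform gives $\|v\|_a^2\le k^C\big(|\pr{Bv}{v}|+\|v\|_{a-1}^2\big)$. We apply this to difference quotients of $u$ along the flow of $T$, which preserves $O$. Since $[T,B]$ has order $2a$, we obtain $\|Tu\|_a\le k^C(\|u\|_a+\|TF\|_{-a})$.

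The function $T^lu$ solves an equation of the same type. Its right-hand side consists of $T^lF$ and operators of order $2a$ applied to $T^ju$ with $j<l$. Induction finishes the proof.
\end{proof}

Fix $\alpha=\frac14\min(s,1-s)$. For $j=0,1$ we write $u\in\D_j$ if there is a moderate smooth function $\gamma_ju$ of $\theta$ such that
$$
u-(\gamma_ju)\,\chi\,d_+^{\,s-j}\in\Xt^{s-j+\frac12+\alpha}.
$$
The next lemma adapts the Vishik--Eskin argument, cf.\ \cite{Es,Gr15}.

\begin{lemma}\label{L:tr}
Let $j\in\{0,1\}$ and $u\in\Xt^{s-j}$. If $Pu$ has moderate norm in $H^{\frac12-s-j+2\alpha}(\Omega)$, then $u\in\D_j$.
\end{lemma}

\begin{proof}
We have $Pu\in X^{-s-j}$. Interpolating with the assumption, by a dyadic decomposition along the flow of $T$, we see that $Pu|_\Omega$ satisfies the bounds of $X^{\frac12-s-j+\alpha}$.

Near $\partial\Omega$ the operator $A-(1-\partial_d^2)^s$ maps $X^m$ to $X^{m-2s+1}$. Indeed, let $B=(1-\partial_d^2-\Delta_{\partial\Omega})^s$. The principal symbol of $A-B$ vanishes on the covectors conormal to the level sets of $d$. So $A-B=B_0+\sum B_iT_i$, where the $B_i$ have order $2s-1$ and the fields $T_i$ are tangential. Further, $0\le B-(1-\partial_d^2)^s\le-\Delta_{\partial\Omega}(1-\partial_d^2)^{s-1}$, and these operators commute.

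Suppose that $u\in\Xt^{s-j+\sigma}$ with $0\le\sigma<\frac12$, and let $\sigma<\sigma'\le\min(\sigma+2\alpha,\frac12+\alpha)$. Then $Au=Pu+\lambda u$ satisfies the bounds of $X^{\sigma'-s-j}$ in $\Omega$. Interior regularity gives $(1-\chi)u\in X^{s-j+\sigma'}$. By the previous paragraph, $(1-\partial_d^2)^s(\chi u)$ lies in $H^{\sigma'-s-j}(\R_+)$ as a function of $d$. Here and below the same holds for all $\theta$-derivatives, with moderate bounds.

We write $(1-\partial_d^2)^s=(1-\partial_d)^s(1+\partial_d)^s$. The powers of $1\pm\partial_d$ preserve supports in $\overline\R_\pm$, respectively. Thus $V=(1+\partial_d)^{s-j}(\chi u)\in L_2(\R)$ is supported in $\overline\R_+$, and $(1+\partial_d)^jV\in H^{\sigma'-j}(\R_+)$. Hence $V\in H^{\sigma'}(\R_+)$.

If $\sigma'<\frac12$, then $V\in H^{\sigma'}(\R)$, so $u\in\Xt^{s-j+\sigma'}$. After finitely many steps we can take $\sigma=\frac12-\alpha$ and $\sigma'=\frac12+\alpha$. Then $V-V(0+)e^{-d}\mathbf 1_{d>0}\in\Ht^{\sigma'}(\R_+)$. It remains to use
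$$
(1+\partial_d)^{j-s}\big(e^{-d}\mathbf 1_{d>0}\big)=d_+^{\,s-j}e^{-d}/\Gamma(s-j+1).\qedhere
$$
\end{proof}

\begin{remark}\label{R:1d}
Let $v\in\Ht^s(\R_+)$ and $((1-\partial_r^2)^s-1)v\in H^{1-s}(\R_+)$. The same proof gives $v=\gamma r^s+O(r^{s+\alpha})$, with continuous dependence on the data. If $\gamma=0$, the iteration continues up to $\sigma'=1$ and gives $v\in\Ht^{s+1}(\R_+)$.
\end{remark}

By Lemmas \ref{L:tan} and \ref{L:tr}, normalized eigenfunctions with eigenvalues in $[\lambda-1,\lambda+1]$ belong to $\D_0$. Since their number is moderate, so do their normalized linear combinations. By the Sobolev embedding in the variable $d$, every $u\in\D_0$ satisfies
\begin{equation}\label{hold}
\partial_\theta^l(u/d^s)\ \text{ has moderate norm in }C^\alpha(\{0\le d\le d_0\}),\qquad l\ge0.
\end{equation}

For a normalized eigenfunction, \eqref{hold} and Lemma \ref{L:int}(a) give $|u|\le k^Cd^s$ in $\Omega$. Outside $\overline\Omega$ we have
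\begin{equation}\label{tail}
Pu(x)=-C_{n,s}\int_\Omega u(\tilde x)|x-\tilde x|^{-n-2s}d\tilde x,
\end{equation}
so $|Pu|\le k^C|d|^{-s}$ there. Since $Pu\in H^{\frac12-s-\alpha}$ and $\frac12-s-\alpha>-\frac12$, this distribution has no part supported on $\partial\Omega$. Thus $\|Pu\|_{L_1}$ is moderate.

We also need Green's formula: for $W\in\D_1$ and $z\in\D_0$,
\begin{equation}\label{green}
\pr{W}{Pz}-\pr{PW}{z}=c_0\int_{\partial\Omega}\gamma_1W\,\gamma_0z\,dS,\qquad c_0=\Gamma(s)\Gamma(s+1).
\end{equation}
Here $Pz$ and $PW$ are restricted to $\Omega$. For the leading terms of $W$ and $z$, which $A$ maps to $C^\infty(\overline\Omega)$, this is \cite[Corollary 4.5]{Gr18}; see also \cite{Ab}. The remainders contribute nothing, as one sees by approximating them with functions in $C_0^\infty(\Omega)$. Adding an element of $\Ht^s(\Omega)$ to $W$ does not change the left-hand side.

\section{Whispering gallery quasimodes}\label{s:wg}

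In this section $h_0\in\mathfrak C$ is fixed and $\Omega_0=\Omega_{h_0}$. We combine the classical Airy ansatz (see, e.g., \cite{BB}) with a boundary layer of width $1/k$. The extension makes the problem for this layer local.

Let $\mathcal X$ be the space of $V\in H^1(\R;\mathsf H)\cap L_2(\R;\mathsf V)$ with $V(r,0)=0$ for $r<0$. We write $\mathcal L_0V=F$ if
$$
\int_\R\big((\partial_rV,\partial_rY)_{\mathsf H}+\mathfrak t(V,Y)\big)dr=\int_\R(F,Y)_{\mathsf H}\,dr
$$
for all $Y\in\mathcal X$ with bounded support in $r$. Fix a smooth real function $\vartheta(r)$ equal to $0$ for $r\le1$ and to $1$ for $r\ge2$.

\begin{lemma}\label{L:layer}
Let $r^lF\in L_2(\R;\mathsf H)$ for all $l$. There are unique $c_F\in\mathbb C$ and $V$ such that $r^lV\in\mathcal X$ for all $l$ and
$$
\mathcal L_0(V+c_F\vartheta\psi)=F.
$$
Moreover, $V(r,0)=\gamma_Fr^s+O(r^{s+\alpha})$ for $0<r\le1$, and all these objects depend continuously on $F$. For $F=(r\vartheta)''\psi$, the number $\ell=c_F$ is real and $\gamma_*=\gamma_F\ne0$.
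\end{lemma}

\begin{proof}
Write $Y=p(r)\psi+Y^\perp$ with $Y^\perp\perp\psi$ in $\mathsf H$. The quadratic form of $\mathcal L_0$ is equivalent to
$$
\|\partial_rY\|^2_{L_2(\R;\mathsf H)}+\|Y^\perp\|^2_{L_2(\R;\mathsf V)}+\|p\|^2_{L_2(\R_-)}.
$$
By the Hardy inequality it controls $\|p/(1+|r|)\|^2_{L_2}$. So $\mathcal L_0Y=F$ has a unique solution in the completion $\dot{\mathcal X}$ of $\mathcal X$. Note that $\vartheta\psi\in\dot{\mathcal X}$.

For $r>0$ we have $-p''=(F,\psi)_{\mathsf H}/\|\psi\|^2_{\mathsf H}$ and $p'\in L_2$. Hence $p$ tends rapidly to a constant $c_F$. Put $V=Y-c_F\vartheta\psi\in\mathcal X$; then $\mathcal L_0V=F+c_F\vartheta''\psi$. Add the rapidly decaying term $\mathbf 1_{r>0}(V,\psi)_{\mathsf H}\psi$ to both sides. The form becomes coercive on $\mathcal X$, and testing with slowly varying truncated polynomial weights gives $r^lV\in\mathcal X$.

Let $v=V|_{y=0}$ and $z\in\Ht^s(\R_+)$. We test with the function whose Fourier transform in $r$ is $\widehat z(\rho)\psi(\sqrt{1+\rho^2}\,y)$. Its norm in $L_2(\R;\mathsf H)$ equals $C\|z\|_{s-1}$. By \eqref{cs0} we obtain $((1-\partial_r^2)^s-1)v\in H^{1-s}(\R_+)$, so Remark \ref{R:1d} applies.

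Now let $F=(r\vartheta)''\psi$. Then $\ell$ is real by uniqueness, and $Y_0=V+(\ell+r)\vartheta\psi$ solves $\mathcal L_0Y_0=0$. Suppose that $\gamma_*=0$, so that $v\in\Ht^{s+1}(\R_+)$. The difference between $V$ and the above extension of $v$ has zero trace. It solves a coercive problem which is invariant under shifts in $r$ and has data smooth in $r$. Therefore $\partial_rV\in\mathcal X$.

It follows that $\partial_rY_0\in\mathcal X+\vartheta\psi$ is a non-zero element of $\dot{\mathcal X}$. It solves $\mathcal L_0\partial_rY_0=0$, since test functions with $\partial_rY\in\mathcal X$ are dense by one-sided mollification. This contradicts uniqueness.
\end{proof}

Let $t\in\R/L\mathbb Z$ be the arc length on $\partial\omega_{h_0}$, and let $\kappa(t)>0$ be the curvature.

\begin{theorem}\label{T:quasi}
Along a sequence $k\to\infty$ there are functions $q=e^{i\varphi(t)}a(t,d)\in\Xt^s$, supported in $\{0\le d\le2d_0\}$, such that $\varphi$ is real, $\varphi'/k\to1$ in $C^\infty$, and the following hold.
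\begin{enumerate}
\item[\rm(i)] $Pq$ is negligible in $H^{1-s}(\Omega_0)$.
\item[\rm(ii)] $\|\partial_t^la\|\le C_lk^C$ with $C$ independent of $l$. For each $\beta>0$ the norm of $q$ in $L_2(\{d>k^{-2/3+\beta}\})$ is negligible.
\item[\rm(iii)] For $0<d\le1/k$ we have $a=d^s\big(a_0(t)+O((kd)^\alpha+k^{-1/3})\big)$ and $\partial_ta=O(d^s)$, where $a_0$ is a fixed smooth function without zeros.
\end{enumerate}
\end{theorem}

\begin{proof}
Near the boundary,
$$
\Delta=\partial_d^2+(1-\kappa d)^{-2}\partial_t^2+a_1\partial_d+a_2\partial_t
$$
with smooth real $a_1,a_2$. Here $a_2(t,0)=(\log\varrho)'$, where $\varrho(t)=|x'|^{n-2}$ for $n\ge3$ and $\varrho=1$ for $n=2$. Put
$$
\varepsilon=k^{-1/3},\quad r=kd,\quad \nu=\varepsilon r,\quad
\varphi=kt+\varepsilon^{-1}\varphi_1(t)+\mu t,\quad \mu\sim\sum_{j\ge0}\mu_j\varepsilon^j.
$$
The operator $e^{-i\varphi}(-k^{-2}\Delta-1)e^{i\varphi}$ has a formal expansion in $\varepsilon$ with coefficients polynomial in $\nu$ or in $r$. In the variables $(t,\nu)$ it is
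$$
\varepsilon^2\mathcal A+\varepsilon^3\big(2\mu-2i\partial_t-i(\log\varrho)'\big)+O(\varepsilon^4),\qquad
\mathcal A=-\partial_\nu^2+2\kappa\nu+2\varphi_1'.
$$
In the variables $(t,r)$ it is $-\partial_r^2+O(\varepsilon^2)$, and the remainder contains at most one derivative in $r$.

We let $-2\varphi_1'(t)$ be the lowest Dirichlet eigenvalue of $-\partial_\nu^2+2\kappa(t)\nu$ on $\R_+$. Let $g(t,\nu)$ be its positive normalized eigenfunction. Then $\partial_\nu g(t,0)^2=2\kappa$. In view of \eqref{cs}, we look for an extension of the quasimode in the form
\begin{equation}\label{ans}
W\sim\chi\,e^{i\varphi}\sum_{j\ge0}\varepsilon^j\big(\vartheta(r)w_j(t,\nu)\psi(y)+V_j(t,r,y)\big).
\end{equation}
The terms are smooth and $L$-periodic in $t$, the $w_j$ are Schwartz functions of $\nu\ge0$, and $r^lV_j\in\mathcal X$ for all $l$.

We require $e^{i\varphi}\sum\varepsilon^jw_j$ to solve the Helmholtz equation formally. This gives
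\begin{equation}\label{outer}
\mathcal Aw_j=\big(2i\partial_t+i(\log\varrho)'\big)w_{j-1}-2\sum_{l=0}^{j-1}\mu_lw_{j-1-l}+R_j.
\end{equation}
In the commutator with $\vartheta$ we expand the $w_j$ at $\nu=0$. This gives
\begin{equation}\label{inner}
\mathcal L_0\big(V_j+w_j(t,0)\vartheta\psi\big)=\partial_\nu w_{j-1}(t,0)\,(r\vartheta)''\psi+F_j.
\end{equation}
Here $R_j$ and $F_j$ are determined by $w_l,V_l,\mu_l$ with $l\le j-2$, and terms with negative indices vanish. By Lemma \ref{L:layer}, equation \eqref{inner} is solvable exactly when
\begin{equation}\label{bc}
w_j(t,0)=\ell\,\partial_\nu w_{j-1}(t,0)+c_{F_j}.
\end{equation}

Write $w_j=p_j(t)g+w_j^\perp$ with $w_j^\perp\perp g$, and start from $w_0^\perp=0$, $V_0=0$. We have $\int_0^\infty g\,\mathcal Aw_j\,d\nu=-w_j(t,0)\partial_\nu g(t,0)$. So the solvability condition for \eqref{outer}, \eqref{bc} is
$$
\big(2i\partial_t+i(\log\varrho)'+2\ell\kappa-2\mu_0\big)p_{j-1}=
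\begin{cases}0,&j=1,\\ 2\mu_{j-1}p_0+\text{known terms},&j\ge2.\end{cases}
$$
For $j=1$ we take $\mu_0=2\pi\ell/L$ and $p_0=\varrho^{-1/2}\exp\big(i\int_0^t(\ell\kappa-\mu_0)\big)$. For $j\ge2$ the condition prescribes $(p_{j-1}/p_0)'$, and we choose $\mu_{j-1}$ so that this derivative has zero mean. Then we find $w_j^\perp$ and $V_j$. Borel summation, continuous in $\varepsilon$, yields $W$ whose residual in the weak equation is negligible in $L_2(dx;\mathsf H)$ on each period.

We claim that all $\mu_j$ are real. We have $W(t+L)=e^{i\Theta}W(t)$ with $\im\Theta=L\im\mu=O(\varepsilon)$. Test the equation with $\zeta(t)W$, where $\zeta'(t)=\zeta_0(t)-\zeta_0(t-L)$ and $\zeta_0\ge0$ is a bump function. The imaginary part shows that
$$
(1-e^{-2\im\Theta})\int\zeta_0\,(1-\kappa d)^{-2}\im(\partial_tW,W)_{\mathsf H}\,dx
$$
is negligible. By \eqref{ans} the integral has order $k^{1/3}$, and the claim follows.

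Thus $\Theta$ is a real continuous function of $k$ tending to infinity. We choose $k$ with $\Theta\in2\pi\mathbb Z$ and put $q=\varepsilon^{-1}k^{-s}W|_{y=0}$. Property (i) follows from \eqref{cs} and \eqref{csL2}. Property (ii) and the inclusion $q\in\Xt^s$ follow from \eqref{ans}. For $r\le1$ only the $V_j$ with $j\ge1$ contribute, so Lemma \ref{L:layer} gives (iii) with $a_0=\gamma_*\sqrt{2\kappa}\,p_0$.
\end{proof}

\section{Perturbation of the boundary}\label{s:pert}

Let $k$ run through the sequence of Theorem \ref{T:quasi}. A {\bf gallery mode} is a family of eigenfunctions $u$ in domains $\Omega_h$, with eigenvalue $k^{2s}$, such that the smooth function $h-h_0$ and the norm $\|u-\re q\|$ are negligible.

In this section $(\Omega,u)$ is either a gallery mode or $(\Omega_0,\re q)$. In both cases $u\in\D_0$, and we put $b=\gamma_0u$. Regard $u/d^s$ and $\re q/d^s$ as functions of $(\theta,d)$, each in its own domain. By \eqref{hold} and interpolation, their difference and its $\theta$-derivative are uniformly negligible. Hence (iii) gives
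\begin{equation}\label{nondeg}
|u|+k^{-1}|\partial_\theta u|\ge cd^s\qquad\text{for }0<d\le c/k.
\end{equation}
It also gives $\min b\le-c$. By \eqref{nondeg} the zeros of $b$ are simple. Since $b$ is moderate,
\begin{equation}\label{sub}
|\{\theta\colon|b(\theta)|\le\delta\}|\le k^C\delta\qquad\text{for all }\delta>0.
\end{equation}

For small $\eta\in C^3(\mathbb S^1)$ put $Y_\eta=\chi\cdot(\eta\n+\eta'\n')$. The diffeomorphism $\Phi=\mathrm{id}+Y_\eta$ maps $\Omega_h$ onto $\Omega_{h+\eta}$. For $U\in\Ht^s(\Omega)$ define $\Phi_*U$ by $\pr{\Phi_*U}{z}=\pr{U}{z\circ\Phi}$, and set
$$
\mathcal F(\eta,U)=\big((P\Phi_*U)\circ\Phi\big)\big|_\Omega\in H^{-s}(\Omega).
$$
For $U\ne0$, the equation $\mathcal F(\eta,U)=0$ means that $\Phi_*U$ is an eigenfunction in $\Omega_{h+\eta}$.

We have $\pr{\mathcal F(\eta,U)}{z}=\pr{P\Phi_*U}{\Phi_*z}$. Changing variables in the Gagliardo form, we see that the linear operator $\mathcal F(\eta,\cdot)$ depends smoothly on $\eta\in C^3$, with derivatives $O(\lambda)$. Its derivative at $\eta=0$ is $\mathcal F'_U\eta=-P\dv(Y_\eta U)+Y_\eta\cdot\nabla PU$.

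Let $U,z\in\D_0$, and let $\eta$ be smooth. Then $\gamma_1\dv(Y_\eta U)=-s\eta\,\gamma_0U$. So \eqref{green} yields a Hadamard formula, cf.\ \cite{DFW}:
\begin{equation}\label{had}
\pr{\mathcal F'_U\eta}{z}=-sc_0\int_{\partial\Omega}\eta\,\gamma_0U\,\gamma_0z\,dS-\pr{\dv(Y_\eta U)}{Pz}-\pr{PU}{\dv(Y_\eta z)}.
\end{equation}

Let $\Pi$ be the spectral projector of the restricted fractional Laplacian in $\Omega$ for the interval $[\lambda-k^{-C_*},\lambda+k^{-C_*}]$. Consider the space
$$
\mathcal Y=\{(b\,\gamma_0z,U)\colon z\in\Ran\Pi,\ U\in\Ht^s(\Omega),\ \Pi U=0\}
$$
with the norm $\|z\|+\|U\|_s$. If this norm is negligible, then $b\,\gamma_0z$ is a negligible smooth function.

\begin{lemma}\label{L:corr}
Fix $C_*$ large enough. Then $\gamma_0$ is injective on $\Ran\Pi$, and the differential $D\mathcal F(0,u)\colon\mathcal Y\to H^{-s}(\Omega)$ has an inverse of moderate norm.

Moreover, there is $C_1$ with the following property. Let $\delta=\|\mathcal F(\eta,U)\|_{H^{-s}(\Omega)}$, and suppose that $\|\eta\|_{C^3}+\|U-u\|_s+\delta\le k^{-2C_1}$. Then $(\eta,U)$ differs from a zero of $\mathcal F$ by an element of $\mathcal Y$ of norm at most $k^{C_1}\delta$.
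\end{lemma}

\begin{proof}
Let $z\in\Ran\Pi$ with $\|z\|=1$. Then $Pz|_\Omega\in\Ran\Pi$ has norm at most $k^{-C_*}$. We apply \eqref{green} to $W=x\cdot\nabla z$ and use $PW=x\cdot\nabla Pz+2sAz$. This gives the Pohozaev identity of \cite{RS} with an error term:
$$
sc_0\int_{\partial\Omega}(x\cdot\n)(\gamma_0z)^2dS=2s\lambda+O(k^{C-C_*}).
$$
Hence $\|\gamma_0z\|_{L_2}\ge c$ for large $C_*$. Since $\gamma_0z$ is moderate, \eqref{sub} implies $\int b^2(\gamma_0z)^2dS\ge k^{-C}$.

For $U=u$ and $\eta=b\,\gamma_0z$, the last two terms in \eqref{had} are $O(k^{C-C_*})$. None of these exponents $C$ depends on $C_*$. So for large $C_*$,
$$
\pr{\mathcal F'_u(b\,\gamma_0z)}{z}\le-k^{-C}.
$$

To solve $\mathcal F'_u\eta+PU=F$ in $\mathcal Y$, we first find $z$ from the projection of this equation onto $\Ran\Pi$. Then we put $U=P^{-1}(1-\Pi)(F-\mathcal F'_u\eta)$. Both steps have moderate norms. The second derivatives of $\mathcal F$ are moderate, so the last assertion follows from the contraction principle.
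\end{proof}

Applying the lemma to $(\Omega_0,\re q)$ with $\eta=0$ and $U=\re q$, we see that {\bf gallery modes exist}. In the next three lemmas $(\Omega,u)$ is a gallery mode.

Let $\mathcal Z$ consist of the unit vectors of $\Ran\Pi$ and the functions $z_x=P^{-1}(1-\Pi)(\Psi_x|_\Omega)$, $x\in\Omega$. By Lemmas \ref{L:tan} and \ref{L:tr}, this family belongs to $\D_0$.

\begin{lemma}\label{L:appr}
Let $W\in\D_1$, and let $PW$ have moderate norm in $H^{-s}(\Omega)$. There is $U\in\Ht^s(\Omega)$ of moderate norm such that
$$
\|P(W-U)\|_{L_2(\Omega)}+\sup_{x\in\Omega}|\pr{W-U}{\Psi_x}|\le C\sup_{z\in\mathcal Z}\Big|\int_{\partial\Omega}\gamma_1W\,\gamma_0z\,dS\Big|.
$$
\end{lemma}

\begin{proof}
Put $U=\Pi W+P^{-1}(1-\Pi)PW$, where $\Pi$ is extended by duality. Then $D=W-U$ satisfies $\Pi D=0$ and $PD|_\Omega\in\Ran\Pi$. By \eqref{green}, for $z\in\Ran\Pi$ and $x\in\Omega$,
$$
\pr{PD}{z}=-c_0\int\gamma_1W\gamma_0z\,dS,\qquad
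\pr{D}{\Psi_x}=\pr{D}{Pz_x}=c_0\int\gamma_1W\gamma_0z_x\,dS.\qedhere
$$
\end{proof}

The next lemma is the place where non-locality is essential.

\begin{lemma}\label{L:pos}
For a moderate smooth $\eta$ there is $v\in\Xt^{s-2}$ such that
$$
Pv=0\ \text{ in }\Omega,\qquad v-\tfrac12\sum_{i,j}\partial_i\partial_j(Y^i_\eta Y^j_\eta u)\in\Xt^{s-1}.
$$
A negligible change of $\eta$ changes $v$ negligibly in $H^{s-2}$. If $b\le-c$ on $\operatorname{supp}\eta$ and $\|\eta\|_{L_2}\ge k^{-C}$, then $v\ge k^{-C'}$ in $\Omega$ for some $C'$.
\end{lemma}

\begin{proof}
Put $O=\R^n\setminus\overline\Omega$, $\zeta=\chi^2\eta^2$ and $f=k^{2-2s}Pu\in X^{-s}$. Then $f$ is supported in $\overline O$, and $Mf=-(\Delta+k^2)u$ by \eqref{fact}.

We have $[M,\zeta]f\in X^{s-1}$. By the Lax--Milgram theorem there is $\sigma_1\in\Ht^{1-s}(O)$ with $M\sigma_1=-[M,\zeta]f$ in $O$. By Lemma \ref{L:tan}, $\sigma_1\in X^{1-s}$. We set
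$$
\sigma=\zeta f+\sigma_1,\qquad v=-\tfrac12M\sigma=\tfrac12\zeta(\Delta+k^2)u-\tfrac12[M,\zeta]f-\tfrac12M\sigma_1.
$$
Then $v=0$ in $O$. Since $\sigma=0$ in $\Omega$, formula \eqref{fact} gives $Pv=0$ in $\Omega$.

Modulo $X^{s-1}$, both $2v$ and $\sum\partial_i\partial_j(Y_\eta^iY_\eta^ju)$ equal $\zeta\partial_d^2u$, because $u\in X^s$. Further, $v$ is linear in $\zeta$ with moderate bounds. This proves the first two assertions.

Now let $b\le-c$ on $\operatorname{supp}\eta$. By \eqref{hold}, $u\le-cd^s/2$ in $\Omega$ within distance $k^{-C}$ of the corresponding part of the boundary. Therefore \eqref{tail} gives, with a larger $C$,
\begin{equation}\label{fpos}
\zeta f\ge c\,\eta^2|d|^{-s}\qquad\text{for }-k^{-C}<d<0.
\end{equation}
Put $\omega_*=\min(|d|,1)^{2s-2}$. The $L_2$ norm and the part of the Gagliardo seminorm over $O\times\Omega$ give
\begin{equation}\label{hardy}
\int_O\sigma_1^2\,\omega_*\,dx\le C\|\sigma_1\|_{1-s}^2\le k^C.
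\end{equation}
By \eqref{fpos}, the negative part $\sigma_-=\max(-\sigma,0)$ is at most $|\sigma_1|$ near $\partial\Omega$. Hence $\int_O\sigma_-^2\omega_*\,dx<\infty$.

We claim that $\sigma_-=0$. In $O$ we have $M\sigma=0$, so $\sigma$ is smooth there. Choose $\chi_j\in C_0^\infty(O)$ with $0\le\chi_j\le1$ and $|\nabla\chi_j|\le C/\min(|d|,1)$, eventually equal to $1$ on each compact subset of $O$. We test the equation with $\chi_j^2\sigma_-$, using \eqref{jump} and the elementary inequality
$$
(p-\tilde p)(a^2p_--\tilde a^2\tilde p_-)\le p_-\tilde p_-(a-\tilde a)^2.
$$
This gives
$$
\|\chi_j\sigma_-\|^2\le\frac12\int_O\sigma_-^2(x)\int_O\big(\chi_j(x)-\chi_j(\tilde x)\big)^2J_k(x-\tilde x)\,d\tilde x\,dx.
$$
For fixed $k$ the inner integral is $O(\omega_*(x))$ and tends to zero pointwise. The claim follows by dominated convergence.

Finally, \eqref{fpos} and \eqref{hardy} yield
$$
\int_{-\rho<d<0}\sigma\,dx\ge c\|\eta\|_{L_2}^2\rho^{1-s}-k^C\rho^{\frac32-s}.
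$$
For $\rho$ equal to a suitable negative power of $k$, this is at least a negative power of $k$. In $\Omega$ we have $v=\frac12J_k*\sigma$, and $J_k\ge ck^{-2s}$ on bounded sets. The lower bound follows.
\end{proof}

We call two pairs $(\Omega_h,u)$ and $(\Omega_{\tilde h},\tilde u)$ with eigenvalue $k^{2s}$ {\bf close} if
$$
\|h-\tilde h\|_{C^{\lfloor k\rfloor}}+\|u-\tilde u\|<e^{-k}.
$$
A family close to a gallery mode is again a gallery mode.

\begin{lemma}\label{L:simple}
Every gallery mode is close to one whose eigenvalue is simple for large $k$.
\end{lemma}

\begin{proof}
For each $k$ choose a close pair for which the multiplicity of $\lambda$ is minimal. Denote it again by $(\Omega,u)$, and let $\mathcal V$ be the eigenspace.

Suppose first that all products $\gamma_0z\,\gamma_0\tilde z$ with $z,\tilde z\in\mathcal V$ lie in $b\,\gamma_0\mathcal V$. The zeros of $b$ are simple and $(\gamma_0z)^2$ vanishes at them, so $g=\gamma_0z/b$ is continuous on $\mathbb S^1$. Multiplication by $g$ preserves the finite-dimensional space $\gamma_0\mathcal V$, which contains $b$. Hence $g$ satisfies a polynomial equation with constant coefficients, and so it is constant. Since $\gamma_0$ is injective on $\mathcal V$, we get $\dim\mathcal V=1$.

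Otherwise there are a smooth $\eta\perp b\,\gamma_0\mathcal V$ and $z,\tilde z\in\mathcal V$ such that $\int\eta\,\gamma_0z\,\gamma_0\tilde z\,dS\ne0$. By \eqref{had}, $\mathcal F'_u\eta\perp\mathcal V$. So $(\eta,U_1)\in\ker D\mathcal F(0,u)$ for some $U_1$. Keep $k$ fixed and let $\tau\to0$. Lemma \ref{L:corr} gives zeros $(\eta_\tau,U_\tau)\to(0,u)$ of $\mathcal F$ with $\eta_\tau=\tau\eta+O(\tau^2)$ in $C^\infty$.

By minimality, $\dim\ker\mathcal F(\eta_\tau,\cdot)\ge\dim\mathcal V$. By compactness these kernels converge to $\mathcal V$, so they contain elements $z_\tau\to z$. Dividing the identity
$$
\pr{\mathcal F(\eta_\tau,z_\tau)-\mathcal F(0,z_\tau)}{\tilde z}=0
$$
by $\tau$, we obtain $\pr{\mathcal F'_z\eta}{\tilde z}=0$ in the limit. This contradicts \eqref{had}.
\end{proof}

\section{Collapse of the nodal set}\label{s:main}

For $n\ge3$ we now view $u$ as a function on the planar section $\omega_h$. For $x\in\omega_h$ let $B_x$ be the planar disk of radius $d(x)/100$ about $x$. We call a gallery mode {\bf positive} if, for every $\beta>0$ and all large $k$,
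\begin{equation}\label{positive}
\begin{aligned}
u(x)&\ge e^{-C\log^2k}&&\text{whenever }d(x)\ge k^{-2/3+\beta},\\
\sup_{B_x}u&\ge e^{-C\log^2k}&&\text{whenever }d(x)\ge k^{-1+\beta}.
\end{aligned}
\end{equation}
By Lemma \ref{L:int}(a), a family close to a positive gallery mode is positive as well.

\begin{theorem}\label{T:pos}
For every $h_0\in\mathfrak C$ there is a positive gallery mode.
\end{theorem}

\begin{proof}
We start from any gallery mode $(\Omega,u)$. We shall perturb it so that the first variation is negligible inside $\Omega$ and the second is close to the function $v$ of Lemma \ref{L:pos}.

{\it The first variation.} Take a moderate function $\zeta_0(\theta)$ supported in $\{b\le-c\}$ and equal to $1$ on an arc of length $k^{-C}$. Put $\eta_0=\zeta_0\cos(\lceil k^p\rceil\theta)$. The functions $\zeta_0b\,\gamma_0z$ with $z\in\mathcal Z$ are uniformly moderate. So for a large fixed $p$, repeated integration by parts shows that
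$$
\sup_{z\in\mathcal Z}\Big|\int_{\partial\Omega}\eta_0\,b\,\gamma_0z\,dS\Big|
$$
is negligible. Also $\|\eta_0\|_{L_2}\ge k^{-C}$.

Lemma \ref{L:appr} applies to $W=\dv(Y_{\eta_0}u)$, since $PW=-\mathcal F'_u\eta_0$ in $\Omega$. We remove the resulting negligible residual by the inverse in Lemma \ref{L:corr}. This gives $\eta_1$ and $U_1$ such that $\eta_1-\eta_0$ is negligible and the function
$$
u_1=U_1-\dv(Y_{\eta_1}u)
$$
solves $Pu_1=0$ in $\Omega$. Moreover, $\sup_x|\pr{u_1}{\Psi_x}|$ is negligible. By Lemma \ref{L:tan}, $U_1\in\Xt^s$.

Let $v$ correspond to $\eta_1$ in Lemma \ref{L:pos}. Comparing it with the function corresponding to $\eta_0$ and using Lemma \ref{L:int}(a), we get
\begin{equation}\label{vlow}
v(x)=\pr{v}{\Psi_x}\ge k^{-C_2}\qquad\text{for }d(x)\ge1/k.
\end{equation}

{\it The second variation.} Let $\eta_2$ be a moderate smooth function, let $U_2\in\Ht^s(\Omega)$ have moderate norm, and let $\tau>0$ be negligible. Put
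$$
\eta=\tau\eta_1+\tau^2\eta_2,\qquad U=u+\tau U_1+\tau^2U_2.
$$
The Taylor formula gives
\begin{equation}\label{taylor}
\Phi_*U=u+\tau u_1+\tau^2u_2+O(\tau^3k^C)\quad\text{in }H^{-3}(\R^n),
\end{equation}
where
$$
u_2=U_2-\dv(Y_{\eta_2}u)+u_2^0,\qquad
u_2^0=-\dv(Y_{\eta_1}U_1)+\tfrac12\sum\partial_i\partial_j(Y^i_{\eta_1}Y^j_{\eta_1}u).
$$

The Taylor coefficients of the smooth map $\tau\mapsto\mathcal F(\eta,U)$ can be computed as distributions in $\Omega$. Since $Pu=Pu_1=0$ there,
\begin{equation}\label{taylorF}
\mathcal F(\eta,U)=\tau^2Pu_2+O(\tau^3k^C)\quad\text{in }H^{-s}(\Omega).
\end{equation}
In particular, $Pu_2^0$ is the second coefficient for $\eta_2=0$, $U_2=0$. So it has moderate norm in $H^{-s}(\Omega)$.

By Lemma \ref{L:pos}, $W_0=v-u_2^0$ lies in $\Xt^{s-1}$. Lemma \ref{L:tr} then gives $W_0\in\D_1$. For a large fixed $N$ we choose
$$
\eta_2=\frac{b\,\gamma_1W_0}{s\,(b^2+k^{-4N})},\qquad W=W_0+\dv(Y_{\eta_2}u).
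$$
Then $\eta_2$ is moderate and $\gamma_1W=k^{-4N}\gamma_1W_0/(b^2+k^{-4N})$. By \eqref{sub} with $\delta=k^{-N}$, the $L_1$ norm of $\gamma_1W$ is at most $k^{C-N}$.

Let $U_2$ be given by Lemma \ref{L:appr} for this $W$. Since $u_2-v=U_2-W$, we obtain
\begin{equation}\label{match}
\|Pu_2\|_{L_2(\Omega)}+\sup_x|\pr{u_2-v}{\Psi_x}|\le k^{C-N}.
\end{equation}
Here $C$ does not depend on $N$, whereas the exponents in \eqref{taylor} and \eqref{taylorF} do.

{\it The exact eigenfunction.} By \eqref{taylorF}, \eqref{match} and Lemma \ref{L:corr}, we can correct $(\eta,U)$ to a zero of $\mathcal F$. The correction has norm $O(\tau^2k^{C-N}+\tau^3k^{C(N)})$. The resulting eigenfunction $\tilde u$ is a gallery mode. For $d(x)\ge2/k$, Lemma \ref{L:int}(a) and \eqref{taylor} give
\begin{equation}\label{final}
\tilde u(x)=u(x)+\tau\pr{u_1}{\Psi_x}+\tau^2v(x)+O(\tau^2k^{C-N}+\tau^3k^{C(N)}).
\end{equation}
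We fix $N>C+C_2+1$.

It remains to choose $\tau$. For every $\beta>0$ the following quantities are negligible:
\begin{itemize}
\item $\sup_x|\pr{u_1}{\Psi_x}|$;
\item the supremum of $|u|$ over $\{d\ge k^{-2/3+\beta}\}$, by Theorem \ref{T:quasi}(ii) and Lemma \ref{L:int}(a);
\item the averages of $u$ against a rescaled non-negative bump function, uniformly over disks in $\omega_h$ of radius at least $k^{-1+\beta}$.
\end{itemize}
For the last item we replace $u$ by $\re q$ and integrate by parts in $t$. Each integration gains a factor $k^{-\beta}$.

By a diagonal argument there is a negligible $\tau\ge e^{-\log^2k}$ such that $\tau^3$ eventually exceeds each of these quantities, for every $\beta$. Then \eqref{vlow} and \eqref{final} give $\tilde u\ge\frac12\tau^2k^{-C_2}$ for $d\ge k^{-2/3+\beta}$. Averaging \eqref{final} over $B_x$ gives the second line of \eqref{positive}.
\end{proof}

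\begin{lemma}\label{L:len}
A positive gallery mode satisfies $\mathcal H^{n-1}(Z(u))=O(k^{1/3+\beta})$ for every $\beta>0$.
\end{lemma}

\begin{proof}
It suffices to estimate the nodal length in $\omega_h$, and we may take $\beta$ small. With $C$ large, put
$$
\mathcal N(x)=\log\frac{k^Cd^{-n}e^{kd}}{\sup_{B_x}|u|}\ge1,\qquad d=d(x).
$$
By Lemma \ref{L:int}(b), the numerator bounds $u$ in the complex ball of radius $d/10$. The Jensen and Crofton formulas then give the standard estimate (see \cite{DF})
\begin{equation}\label{jensen}
\mathcal H^1\big(Z(u)\cap\tfrac14B_x\big)\le C\,d\,\mathcal N(x).
\end{equation}

By \eqref{positive}, $Z(u)\subset\{d<k^{-2/3+\beta}\}$. We split this layer into dyadic strips. A strip at distance $d$ is covered by $C/d$ disks $\frac14B_x$, so it contributes at most $C\sup\mathcal N$. There are three ranges.

For $k^{-1+\beta}\le d\le k^{-2/3+\beta}$, the bounds \eqref{positive} give $\mathcal N\le C(kd+\log^2k)$. These strips contribute $O(k^{1/3+\beta})$.

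Next let $c/k\le d\le k^{-1+\beta}$. If $x\in B_{\tilde x}$ and $d(\tilde x)\le d(x)$, the two-constants theorem on complex lines through $\tilde x$ gives $\mathcal N(\tilde x)\le C(n)\mathcal N(x)$. We reach this range from the previous one in $O(\beta\log k)$ such steps along the normal. Hence $\mathcal N\le k^{C\beta}$ with $C$ independent of $\beta$. For small $\beta$ these strips contribute $O(k^{1/3})$.

Finally let $d\le c/k$. By \eqref{nondeg} and \eqref{hold} with $l=2$, we have $\sup_{B_x}|u|\ge k^{-C}d^{s+1}$. Thus $\mathcal N\le C\log(1/d)$. Moreover, \eqref{hold} gives $|b(\theta)|\le k^Cd^\alpha$ on every disk $B_x$ that meets $Z(u)$. By \eqref{sub}, only $Cd^{-1}\min(1,k^Cd^\alpha)$ disks are needed in such a strip. So these strips contribute
$$
C\sum_{d=2^{-j}}\min(1,k^Cd^\alpha)\log(1/d)=O(\log^2k).\qedhere
$$
\end{proof}

We can now prove the main result.

\begin{theorem}\label{T:main}
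Let $n\ge2$ and $s\in(0,1)$. There is a dense $G_\delta$ subset of $\mathfrak C$ with the following property. For each $h$ in it, the domain $\Omega_h$ has eigenfunctions $u_j$ with eigenvalues $k_j^{2s}\to\infty$ such that
$$
u_j(x)>0\ \text{ for }\ d(x)\ge k_j^{-2/3+o(1)},\qquad
\mathcal H^{n-1}(Z(u_j))\le k_j^{1/3+o(1)}.
$$
In particular, \eqref{yau} fails. For $n=2$ we have $\mathcal H^1(Z(u_j))=k_j^{1/3+o(1)}$.
\end{theorem}

\begin{proof}
Let $S_m$ be the set of $h\in\mathfrak C$ for which $\Omega_h$ has an eigenfunction with $k>m$ such that
$$
u>0\ \text{ for }d\ge k^{-2/3+1/m},\qquad \mathcal H^{n-1}(Z(u))\le k^{1/3+1/m}.
$$
By the Baire theorem it suffices to show that the interior of $S_m$ is dense.

Fix $h_0\in\mathfrak C$. Theorem \ref{T:pos} and Lemma \ref{L:simple} give a positive gallery mode with simple eigenvalues in domains $\Omega_{h_k}$, where $h_k\to h_0$. Suppose that $h_k$ is not interior to $S_m$ for infinitely many $k$. Then we can choose $\tilde h_k\notin S_m$ as near to $h_k$ as we wish.

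A simple eigenvalue and its eigenfunction depend continuously on $h$. We dilate $\Omega_{\tilde h_k}$ by a factor near $1$ to restore the eigenvalue $k^{2s}$. For a suitable choice of $\tilde h_k$, the resulting family is close to our gallery mode and is therefore positive. By \eqref{positive} and Lemma \ref{L:len} with $\beta=\frac1{2m}$, we get $\tilde h_k\in S_m$ for large $k$, a contradiction.

The last assertion follows from Theorem \ref{T:low}.
\end{proof}

\begin{remark}
Every compact subset of $\Omega_h$ eventually lies in a single nodal domain of $u_j$, and $|\{u_j<0\}|\to0$. Neither can happen for $s=1$, where $M$ is the identity and the kernel $J$ disappears.
\end{remark}

\begin{remark}
We do not determine the optimal exponent for $n\ge3$. Nor do we decide whether \eqref{yau} holds in domains with analytic boundary.
\end{remark}

\end{document}
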